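\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\Om{\Omega}
\def\De{\Delta}
\def\Ga{\Gamma}
\def\al{\alpha}
\def\de{\delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\te{\theta}
\def\fhi{\varphi}
\def\pa{\partial}
\def\na{\nabla}
\def\veps{\varepsilon}
\def\ovr{\overline}
\newcommand{\dist}{\mathop{\mathrm{dist}}}

\begin{document}

\title[Serrin's problem in unbounded planar domains]{Serrin's problem in unbounded planar domains: periodicity and classification of the solutions in a half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of Serrin's overdetermined problem in the planar domains that are contained in a half-plane. They are discs, strips, and the members of a single one-parameter family of periodic bands, which joins the strip to a chain of tangent discs. No periodicity, topological condition or bound at infinity is assumed. The result holds for the torsion problem and the eigenvalue problem and, more generally, for $\De u+f(u)=0$ with $f(t)/t$ non-increasing, whenever a strip is among the solutions. It is the analog of the theorem of Korevaar, Kusner and Solomon on constant mean curvature surfaces with two ends. The main step shows that a band is determined by the values of $u$ and $\na u$ at one point of its axis.
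\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be a domain in $\RR^N$ and let $u$ be a positive solution of a semilinear elliptic equation that vanishes on $\pa\Om$. If $\Om$ is bounded, the method of moving planes shows that it is a ball as soon as $|\na u|$ is constant on $\pa\Om$ (Serrin \cite{Se}), or $u$ is constant on a surface parallel to $\pa\Om$. Both statements are stable: see \cite{ABR,CMV,MP} for the former and Ciraolo, Magnanini and Sakaguchi \cite{CMS} for the latter. The constants in those estimates depend on the diameter of $\Om$, and when the diameter is infinite the symmetry itself breaks down. Moving planes can then be started only in some directions, and they give no information on the remaining ones. In this paper we supply that information for Serrin's problem in the plane.

We begin with the model case, the overdetermined \emph{torsion} problem
\begin{equation}\label{torsion}
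-\De u=1,\ \ u>0\ \mbox{ in }\Om\subset\RR^2,\qquad u=0,\ \ |\na u|=1\ \mbox{ on }\pa\Om .
\end{equation}
Here and below, a \emph{solution} is a pair $(\Om,u)$, where $\Om\ne\RR^2$ is a connected open set of class $C^2$ and $u\in C^2(\ovr\Om)$. These regularity assumptions are only local. We always set $u=0$ outside $\Om$. The disc of radius $2$ and the strip $\{|y|<1\}$ are solutions of \eqref{torsion}.

\begin{theorem}\label{th:torsion}
Up to rigid motions, the solutions of \eqref{torsion} that are contained in a half-plane are the disc of radius $2$ and the members of one continuous family
$$
\Om_\mu=\{(x,y):|y|<\fhi_\mu(x)\},\qquad \mu=\min_{x\in\RR}u(x,0)\in(0,1/2].
$$
The domain $\Om_{1/2}$ is the strip. For $\mu<1/2$, the function $\fhi_\mu$ is even and periodic, with exactly one maximum and one minimum in each period. As $\mu\to0$, the solutions converge to a chain of tangent discs.
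\end{theorem}

Berestycki, Caffarelli and Nirenberg \cite{BCN} started the study of Serrin's problem in unbounded domains. Much of the later work has been guided by the analogy with surfaces of constant mean curvature. Domains resembling Delaunay's unduloids were obtained by local bifurcation from cylinders and strips: in \cite{Si,ScS} for the eigenvalue problem, in \cite{FMW} for the torsion problem, and in \cite{RSW} for general equations. On the side of rigidity, harmonic solutions in finitely connected planar domains are classified in \cite{Tr}, planar domains with connected unbounded boundary are treated in \cite{RRS}, and weakly stable solutions of the torsion problem in \cite{EK}.

Two papers are closest to this one. Ros and Sicbaldi \cite{RS} adapted the reflection arguments of Meeks \cite{Me} and of Korevaar, Kusner and Solomon \cite{KKS}. They showed that a planar solution in a half-plane is a disc, an epigraph, or a domain $\{|y|<\fhi(x)\}$. For a surface of constant mean curvature, the classification is finished at this point, because the profile of a surface of revolution solves an ordinary differential equation. In Serrin's problem $\fhi$ solves a nonlocal equation. To our knowledge it was not known whether $\fhi$ must be periodic, nor how many solutions there are. For the torsion problem, Cerezo, Fern\'andez and Mira \cite{CFM} have recently described the periodic bands in terms of the mKdV hierarchy, and have constructed by elliptic functions a family that goes from the strip to a chain of discs. Thus, what is new in Theorem \ref{th:torsion} is that there is only one such family and that \emph{nothing else exists}.

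Our proof does not use integrability, and it applies to the problem
\begin{equation}\label{pb}
\De u+f(u)=0,\ \ u>0\ \mbox{ in }\Om\subset\RR^2,\qquad u=0,\ \ |\na u|=c>0\ \mbox{ on }\pa\Om .
\end{equation}
We set $F(t)=\int_0^tf$ and assume throughout that
\begin{equation}\label{hyp}
f\mbox{ is Lipschitz on }[0,\infty),\qquad \frac{f(t)}{t}\mbox{ is non-increasing},\qquad c^2<2\sup F .
\end{equation}
This covers $f=1$ and $f(t)=\la t$, $\la>0$, for every $c$. It also covers the Allen--Cahn nonlinearity $t-t^3$, modified for large $t$, when $c^2<1/2$.

By \eqref{hyp}, $f(0)\ge0$ and there is $t_*\in(0,\infty]$ such that $f>0$ on $(0,t_*)$ and $f\le 0$ on $[t_*,\infty)$. The last condition in \eqref{hyp} says that there is a (unique) number $m_0\in(0,t_*)$ with
$$
2F(m_0)=c^2 .
$$
Then the solution of $U''+f(U)=0$, $U(0)=m_0$, $U'(0)=0$ has a first zero $b_0$, and $U(y)$ solves \eqref{pb} in $\{|y|<b_0\}$. We call this solution \emph{the strip}.

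\begin{theorem}\label{th:rigidity}
Assume \eqref{hyp} and let $(\Om,u)$ be a solution of \eqref{pb} with $\Om$ contained in a half-plane. Then, after a rigid motion, one of the following cases occurs:
\begin{enumerate}
\item[(i)] $\Om$ is a disc and $u$ is radial;
\item[(ii)] $(\Om,u)$ is the strip;
\item[(iii)] $\Om=\{|y|<\fhi(x)\}$ with $\fhi>0$, $u$ is even in $x$ and in $y$ and $2L$-periodic in $x$ for some $L>0$, and
$$
u_y<0\ \mbox{ in }\ovr\Om\cap\{y>0\},\qquad u_x>0\ \mbox{ in }\ovr\Om\cap\{0<x<L\}.
$$
\end{enumerate}
In case {\rm(iii)}, the number $\mu=u(0,0)$ belongs to $(0,m_0)$ and determines the solution.
\end{theorem}

\begin{theorem}\label{th:existence}
Assume also that $f\in C^\infty([0,\infty))$. Then for every $\mu\in(0,m_0)$ there is a solution $u_\mu$ of type {\rm(iii)} with $u_\mu(0,0)=\mu$. In the topology of locally uniform convergence, $u_\mu$ depends continuously on $\mu$ and tends to the strip as $\mu\to m_0$. As $\mu\to0$, its half-period $L_\mu$ tends to a number $X>0$, and $u_\mu(x+L_\mu,y)$ tends to a function that is a radial solution of \eqref{pb} in each of the discs $B_X((2jX,0))$, $j\in\ZZ$, and is zero elsewhere.
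\end{theorem}

Theorem \ref{th:torsion} is the case $f=1$, $c=1$ of these two results.

A domain has \emph{$k$ ends} if, outside a large disc, its closure consists of $k$ pieces diffeomorphic to $[0,1]\times[0,\infty)$. It is proved in \cite{RS} that, if such a domain supports a solution of \eqref{pb} and does not contain arbitrarily large discs, then each end stays at a bounded distance from a straight line, and hence from a half-line. The condition on discs is always satisfied here (Lemma \ref{lm:bounds}), and a bounded neighborhood of two half-lines lies in a half-plane. We thus obtain the counterpart of the classification in \cite{KKS} of the surfaces with two ends.

\begin{cor}
Under \eqref{hyp}, a solution of \eqref{pb} with at most two ends is of one of the types {\rm(i)--(iii)}.
\end{cor}

The proof goes as follows. Moving planes reduce the problem to domains that are symmetric about the $x$-axis. We compare two solutions with the same axis, and we look at the regions of the upper half-plane in which one of them exceeds the other. Each region must meet the axis, because the level curves, written as graphs over the axis, solve an elliptic problem that is invariant under vertical translations. On the other hand, no region can be enclosed in the interior of the two domains, because $f(t)/t$ is non-increasing. By planar topology, the difference of the two solutions can then have only simple zeros on the axis. Hence $x\mapsto u(x,0)$ has the uniqueness property of the solutions of a second order ordinary differential equation, and each of its critical points gives a line of symmetry. A balance of forces excludes fronts and solitary waves. The existence of the family follows by continuation in $\mu$.

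We do not treat domains with three or more ends, the parallel surface condition of \cite{CMS}, or dimensions $N\ge3$. In the last case, translating a profile away from the axis of revolution is not a symmetry of the equation, and the proof of Lemma \ref{lm:nodal} fails.

In Section \ref{sec:planes} we apply the method of moving planes. Section \ref{sec:periodic} contains the proof of Theorem \ref{th:rigidity}, and Section \ref{sec:existence} that of Theorem \ref{th:existence}.

\section{Moving planes and axial symmetry}\label{sec:planes}

The results of this section are essentially those of \cite{RS}, and the idea of tilting the planes comes from \cite{KKS}. We give the proofs, since we need the monotonicity of $u$ and uniform bounds.

We denote by $\La$ the Lipschitz constant of $f$, by $\nu$ the exterior normal to $\pa\Om$, and by $C$ constants that depend only on $f$ and $c$, unless otherwise stated. The difference $w$ of two solutions satisfies $|\De w|\le\La|w|$ where both are positive. It follows that
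\begin{equation}\label{ucp}
\mbox{two solutions that agree and are positive on an open set coincide.}
\end{equation}
Indeed, by unique continuation they agree on a component of $\Om_1\cap\Om_2$. Both vanish on the boundary of that component, which is therefore equal to $\Om_1$ and to $\Om_2$.

\begin{lm}\label{lm:bounds}
There is $R=R(f,c)$ such that no solution of \eqref{pb} contains a closed disc of radius $R$. Moreover, every solution satisfies
$$
u\le C\dist(\cdot,\pa\Om)\le CR,\qquad |\na u|\le C,\qquad u\le t_*\qquad\mbox{in }\Om .
$$
\end{lm}

\begin{proof}
Fix $m_1\in(m_0,t_*)$ and let $V''+\veps V'+f(V)=0$, $V(0)=m_1$, $V'(0)=0$. Since $2F(m_1)>c^2$, for small $\veps>0$ the function $V$ decreases to a first zero $\ell$, with $|V'(\ell)|>c$. Set $R=\ell+1/\veps$ and $v(p)=V((|p|-1/\veps)_+)$. Then $v\in C^{1,1}(\ovr B_R)$ and $\De v+f(v)\ge0$. By \eqref{hyp}, the same inequality holds for $\tau v$, $0<\tau\le1$.

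If $\ovr B_R(p_0)\subset\Om$, we let $\tau$ grow from $0$ to $1$, and the strong maximum principle gives $u\ge v(\cdot-p_0)$. We now move the disc until it touches $\pa\Om$. At the point of contact we get $c=|\na u|\ge|V'(\ell)|>c$, a contradiction.

Next, let $p\in\Om$ and $d=\dist(p,\pa\Om)\le R$. Harnack's inequality gives $u(p)\le C(\inf_{B_{d/2}(p)}u+d^2)$. Since $\De u\le\La u$, Hopf's barrier in $B_d(p)\setminus B_{d/2}(p)$ gives $\inf_{B_{d/2}(p)}u\le Ccd$. Thus $u(p)\le Cd$, and interior estimates give $|\na u(p)|\le C$. Finally, $(u-t_*)_+$ is bounded and subharmonic in $\RR^2$ and vanishes somewhere, so it is zero.
\end{proof}

The next lemma is the local step of Serrin's argument.

\begin{lm}\label{lm:contact}
Let $e$ be a unit vector, let $p^*$ be the reflection of $p$ about $\pi=\{p\cdot e=h\}$, and suppose that $u$ is not symmetric about $\pi$. Let $P\in\ovr\Om$ satisfy $P\cdot e\ge h$, and assume that $u(p)\le u(p^*)$ for all $p$ near $P$ with $p\cdot e>h$.

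Then $u(P)<u(P^*)$ if $P\notin\pi$, and $\pa_eu(P)<0$ if $P\in\pi$.
\end{lm}

\begin{proof}
In $\Om\cap\{p\cdot e>h\}$ and near $P$, the function $w(p)=u(p^*)-u(p)$ is non-negative and satisfies $|\De w|\le\La w$. By \eqref{ucp} and the strong maximum principle, it is positive there. If $P\in\Om$, the conclusion follows from this and from Hopf's lemma.

Let $P\in\pa\Om\setminus\pi$. If $u(P^*)=0$, then $\pa\Om$ and its reflection are tangent at $P$. Hence $w(P)=0$ and $\na w(P)=0$, against Hopf's lemma.

Let $P\in\pa\Om\cap\pi$. The assumption excludes $\nu(P)\cdot e<0$. If $\nu(P)\cdot e=0$, then $u_{\nu e}(P)=0$, because $|\na u|$ is constant on $\pa\Om$. So $w$ vanishes at $P$ with its first and second derivatives, against Serrin's corner lemma \cite{Se}. Therefore $\pa_eu(P)=-c\,\nu(P)\cdot e<0$.
\end{proof}

We say that $(P,Q)$ is an \emph{$e$-pair} if $P-Q$ is a positive multiple of $e$ and $u(P)>u(Q)$. Its \emph{height} is $(P+Q)\cdot e/2$.

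\begin{lm}\label{lm:pairs}
Let $(P_j,Q_j)$ be $e_j$-pairs of height $h_j$, with $e_j\to e$, $P_j\to P$ and $h_j\to h$. Then either $u$ is symmetric about $\{p\cdot e=h\}$, or there are $e$-pairs $(P',Q')$ of height greater than $h$ with $P'$ arbitrarily close to $P$.
\end{lm}

\begin{proof}
We have $P\in\ovr\Om$, $Q_j\to P^*$ and $u(P)\ge u(P^*)$. The segment $[Q_j,P_j]$ contains a point of $\Om$ where $\pa_{e_j}u>0$, so that $\pa_eu(P)\ge0$ if $P=P^*$. If $u$ is not symmetric, Lemma \ref{lm:contact} then gives $e$-pairs $(p,p^*)$ with $p$ arbitrarily close to $P$. It is enough to translate them slightly in the direction $e$.
\end{proof}

We call \emph{band} a solution such that $\Om=\{|y|<\fhi(x)\}$, with $\fhi\in C^2(\RR)$ positive and bounded, $u$ is even in $y$, and $u_y<0$ in $\ovr\Om\cap\{y>0\}$.

\begin{theorem}\label{th:band}
An unbounded solution contained in a half-plane is a band, after a rigid motion.
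\end{theorem}

\begin{proof}
We first show that $\Om$ cannot lie in a \emph{wedge}, that is, in the intersection of two half-planes with non-parallel boundaries. If it does, the caps $\ovr\Om\cap\{p\cdot e\ge h\}$ are compact for all $e$ in an open arc of directions. Suppose that $e$-pairs exist for one such $e$. Lemma \ref{lm:pairs}, applied to a sequence of pairs that maximizes the height, shows that $u$ is symmetric about a line orthogonal to $e$. Then $\Om$ is bounded. If no such pair exists, $u$ is non-increasing in all these directions. Then $\Om$ contains a cone, against Lemma \ref{lm:bounds}.

Now let $\Om\subset\{y<0\}$. By the above, $u$ has no oblique line of symmetry. Set $e_\te=(\sin\te,\cos\te)$, and call $P\cdot(\cos\te,-\sin\te)$ the \emph{abscissa} of an $e_\te$-pair $(P,Q)$.

There exist $e_0$-pairs. Otherwise, $\Om$ would be invariant under downward translations. By Lemma \ref{lm:bounds}, its projection on the $x$-axis would be a bounded interval, and $\Om$ would lie in a wedge. Let $\la\le0$ be the supremum of the heights of the $e_0$-pairs.

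We claim that $u$ is symmetric about a line $\{y=h\}$ with $h\ge\la$. Suppose not. By Lemma \ref{lm:pairs} and compactness, there is $\de>0$ such that every $e_\te$-pair with $|\te|\le\de$ and abscissa in $[-\de,\de]$ has height at most $\la-\de$. Take an $e_0$-pair of height greater than $\la-\de$. Up to changing $x$ into $-x$, its abscissa is positive. For a small $\te<0$, there is then an $e_\te$-pair with positive abscissa and height greater than $\la-\de$. Consider a sequence that maximizes the height among the $e_\te$-pairs with non-negative abscissa. It is bounded, because $\te<0$ and $\Om\subset\{y<0\}$, and its abscissae are eventually greater than $\de$. Lemma \ref{lm:pairs} now produces an oblique line of symmetry. This contradiction proves the claim.

We translate so that $h=0$. Then $\Om$ lies in a horizontal strip, and no $e_0$-pair has positive height. Lemma \ref{lm:contact}, applied to the lines $\{y=h'\}$ with $h'>0$, gives $u_y<0$ in $\ovr\Om\cap\{y>0\}$. The projection of $\Om$ on the $x$-axis is an interval, and it is all of $\RR$ because $\Om$ does not lie in a wedge. The implicit function theorem concludes the proof.
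\end{proof}

\begin{lm}\label{lm:height}
Every band satisfies $\fhi\le6R$.
\end{lm}

\begin{proof}
Let $I$ be a component of $\{\fhi>2R\}$. By Lemma \ref{lm:bounds} we may suppose that $I\subset(-R,R)$. Set $\Om'=\{x\in I,\ 2R<y<\fhi(x)\}$ and $e=(1,1)/\sqrt2$.

No $e$-pair $(P,Q)$ with $P\in\Om'$ has height greater than $3R/\sqrt2$. Otherwise, along a sequence of such pairs that maximizes the height, $P$ would converge to a point with $y>2R$, near which $\Om$ and $\Om'$ coincide. Lemma \ref{lm:pairs} would then give an oblique line of symmetry.

Hence, if $(x,y)\in\Om'$ and $y>6R$, we have $u(x-s,y-s)\ge u(x,y)>0$ for $0\le s\le2R$. This gives $[x-2R,x]\subset I$, which is impossible.
\end{proof}

\section{Periodicity and uniqueness}\label{sec:periodic}

For a band we set
$$
m(x)=u(x,0).
$$
For $0\le t<m(x)$, let $Y(x,t)\in(0,\fhi(x)]$ be defined by $u(x,Y(x,t))=t$, and set $Y(x,t)=0$ for $t\ge m(x)$. This is the height function used in the theory of water waves (see \cite{CS}). It is continuous on $\RR\times[0,\infty)$ and of class $C^2$ on $\{0\le t<m(x)\}$. On the latter set we put
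$$
V=\na u(x,Y),\qquad A=u_x(x,Y),\qquad q=-\frac1{u_y(x,Y)}>0 .
$$
Then $V=(A,-1/q)$ and $(Y_x,Y_t)=(qA,-q)$. By the chain rule, \eqref{pb} becomes
\begin{equation}\label{hodograph}
\pa_xA+\frac12\,\pa_t|V|^2=-f(t),\qquad |V|^2=c^2\ \mbox{ for }t=0 .
\end{equation}

\begin{lm}\label{lm:nodal}
Let $u_1$ and $u_2$ be two bands. Every connected component of $\{u_2>u_1\}\cap\{y\ge0\}$ meets the axis $\{y=0\}$.
\end{lm}

\begin{proof}
Suppose that a component $D$ does not meet the axis, and set $\de=Y_2-Y_1$. If $\de(x,t)>0$, then $u_1\le t<u_2$ on the segment $\{x\}\times[Y_1(x,t),Y_2(x,t))$. Given $p=(\bar x,\bar y)\in D$, choose $\bar t$ with $u_1(p)<\bar t<u_2(p)$. Then $\de(\bar x,\bar t)>0$, and the corresponding segment contains $p$.

Let $D^*$ be the component of $\{\de>0\}$ in $\RR\times[0,\infty)$ that contains $(\bar x,\bar t)$. By continuity, $(x,Y_1(x,t))\in D$ for all $(x,t)\in D^*$. Therefore $Y_2>Y_1>0$ on $D^*$, that is, $D^*\subset\{t<\min(m_1,m_2)\}$.

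Let $\eta=\eta(x)$ be equal to $1$ for $|x|\le T$ and to $0$ for $|x|\ge2T$, with $|\eta'|\le1/T$. For $\veps>0$, the function $\psi=\eta^2(\de-\veps)_+\chi_{D^*}$ is Lipschitz, and its support is a compact subset of $D^*$. We subtract the equations \eqref{hodograph} for $u_1$ and $u_2$ and integrate by parts. There is no contribution from $t=0$, and we get
$$
\iint\Big\{(A_2-A_1)\,\psi_x+\frac12\,(|V_2|^2-|V_1|^2)\,\psi_t\Big\}\,dx\,dt=0 .
$$
A direct computation gives
$$
(A_2-A_1)\,\de_x+\frac12\,(|V_2|^2-|V_1|^2)\,\de_t=\frac12\,W,\qquad W=(q_1+q_2)\,|V_2-V_1|^2 .
$$
Thus, with all integrals taken over $D^*\cap\{\de>\veps\}$,
$$
\frac12\iint W\eta^2=-2\iint(A_2-A_1)(\de-\veps)\,\eta\eta'\le\frac14\iint W\eta^2+4\iint\frac{\de^2\,\eta'^2}{q_1+q_2}.
$$
By Lemmas \ref{lm:bounds} and \ref{lm:height}, the quantities $\de$, $t$ and $1/q_1$ are bounded on $D^*$. So the last integral is at most $C/T$.

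Letting $T\to\infty$ and then $\veps\to0$, we find that $V_1=V_2$ on $D^*$. Hence $\na\de=0$, and $\de$ is a positive constant on $D^*$. Then $D^*$ is both open and closed in $\RR\times[0,\infty)$. This is absurd, since $\de=0$ for large $t$.
\end{proof}

The following theorem replaces the ordinary differential equation of Delaunay's surfaces. For another use of planar nodal domains in a nonlocal uniqueness problem, see \cite{FL}.

\begin{theorem}\label{th:cauchy}
Let $u_1$ and $u_2$ be two bands. If $m_1(x_0)=m_2(x_0)$ and $m_1'(x_0)=m_2'(x_0)$ for some $x_0$, then $u_1\equiv u_2$.
\end{theorem}

\begin{proof}
Let $x_0=0$ and suppose that $w=u_1-u_2\not\equiv0$. By \eqref{ucp}, $w$ does not vanish identically near the origin, where $|\De w|\le\La|w|$. By the theorem of Hartman and Wintner \cite{HW}, $w$ is asymptotic at the origin to a non-zero homogeneous harmonic polynomial. Since $w$ is even in $y$ and $w(0)=0$, $\na w(0)=0$, in polar coordinates we have
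$$
w=\kappa\,r^k\cos k\vartheta+o(r^k),\qquad k\ge2,\quad\kappa\ne0 .
$$
We may suppose that $\kappa>0$. Then, near the origin, $w>0$ on the rays $\vartheta=0$ and $\vartheta=2\pi/k$, while $w<0$ on the ray $\vartheta=\pi/k$.

By Lemma \ref{lm:nodal}, there is a simple polygonal arc that leaves the origin along the ray $\vartheta=\pi/k$, runs in $\{w<0,\ y>0\}$, and ends at a point of the axis where $w<0$. The arc and its reflection about the axis form a Jordan curve. Let $G$ be its interior. We have $w\le0$ on $\pa G$ and $\pa G\subset\Om_2$. Since $\Om_2$ is simply connected, $\ovr G\subset\Om_2$.

Near the origin, $G$ coincides with one of the two sectors bounded by the rays $\vartheta=\pm\pi/k$. One of them contains the ray $\vartheta=0$ and the other contains the ray $\vartheta=2\pi/k$. In either case $w$ is positive somewhere in $G$. Therefore
$$
\tau=\max_{\ovr G}\frac{u_1}{u_2}>1,
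$$
and the maximum is not attained on $\pa G$. Near a maximum point both functions are positive, and \eqref{hyp} gives
$$
-\De(\tau u_2-u_1)=\tau f(u_2)-f(u_1)\ge f(\tau u_2)-f(u_1)\ge-\La\,(\tau u_2-u_1).
$$
By the strong maximum principle, the set of maximum points is open in $G$. It is also closed in $G$, so $u_1=\tau u_2$ on $\ovr G$. This contradicts $w\le0$ on $\pa G$.
\end{proof}

We also need the balance of the vertical forces, which is a Hamiltonian identity in the sense of \cite{Gu}.

\begin{lm}\label{lm:force}
For a band, the function $K(x)=-\int_0^{\fhi(x)}u_xu_y\,dy$ satisfies $|K|\le C$ and
\begin{equation}\label{force}
K'=\frac12\,m'^2+\frac12\,c^2-F(m).
\end{equation}
If $m$ is monotone on a half-line, then it tends to $m_0$ along it.
\end{lm}

\begin{proof}
The vector field $\big(u_xu_y,\ \frac12(u_y^2-u_x^2)+F(u)\big)$ is divergence free. We integrate its divergence in $y$, and use that $u_y=0$ for $y=0$, while $u_x=-\fhi'u_y$ and $|\na u|=c$ for $y=\fhi(x)$. This gives \eqref{force}.

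If $m$ is monotone on a half-line, it has a limit $\ell\le t_*$, and $\int m'^2\le C\int|m'|<\infty$ there. Since $K$ is bounded, \eqref{force} gives $2F(\ell)=c^2$, that is, $\ell=m_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rigidity}]
If $\Om$ is bounded, (i) holds by \cite{Se}. Otherwise, by Theorem \ref{th:band}, we may suppose that $u$ is a band. Theorem \ref{th:cauchy}, applied to $u$ and $u(2\la-x,y)$, shows that
\begin{equation}\label{critical}
m'(\la)=0\quad\mbox{if and only if}\quad u(2\la-x,y)\equiv u(x,y).
\end{equation}
By Lemma \ref{lm:force}, $m$ cannot be strictly monotone on $\RR$. So we may suppose that $m'(0)=0$, and then $u$ is even in $x$. By \eqref{critical}, $m'(\la)=0$ if and only if $2\la$ is a period of $u$. The critical points of $m$ thus form a closed subgroup of $\RR$, and there are three cases.

\smallskip
(a) \emph{The subgroup is $\RR$.} Then $u$ does not depend on $x$, $m\equiv m_0$ by Lemma \ref{lm:force}, and we obtain the strip.

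\smallskip
(b) \emph{The subgroup is $\{0\}$.} We show that this cannot happen. On $(0,\infty)$ the derivative $m'$ has a constant sign $s=\pm1$, and $m\to m_0$ at infinity. For $\la>0$ we set
$$
w_\la(x,y)=u(x,y)-u(2\la-x,y).
$$
This function vanishes for $x=\la$, and $s\,w_\la(x,0)>0$ for $x>\la$. A component of $\{s\,w_\la<0\}\cap\{y\ge0\}$ lying in $\{x>\la\}$ cannot meet the axis. By Lemma \ref{lm:nodal}, there is none. Hence $s\,u_x\ge0$ and $sK\ge0$ for $x>0$. Moreover,
\begin{equation}\label{integrable}
\int_0^\infty sK\,dx\le C\int_0^{6R}\!\!\int_0^\infty s\,u_x\,dx\,dy<\infty .
\end{equation}
It is now enough to prove that $sK'>0$ for large $x$, since this contradicts \eqref{integrable}.

If $s=1$, then $m<m_0$, and $K'>0$ by \eqref{force}. If $s=-1$, then $m>m_0$, so that $\Om$ contains a strip of fixed width about the axis. By interior estimates, $m$ is bounded in $C^{2,\al}$, and hence $m''\to0$ at infinity. Given $\veps>0$, for large $x$ and all $h>0$ we have
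$$
0\le m(x+h)-m_0\le m(x)-m_0+m'(x)\,h+\veps h^2/2 .
$$
Choosing $h=|m'(x)|/\veps$ gives $m'^2\le2\veps\,(m-m_0)$. Since $f(m_0)>0$, \eqref{force} shows that $K'<0$ for large $x$.

\smallskip
(c) \emph{The subgroup is $L\ZZ$, with $L>0$.} Then $u$ is $2L$-periodic and, up to a translation by $L$, $m'>0$ on $(0,L)$. For $0<\la<L$, the function $w_\la$ vanishes for $x=\la$ and for $x=\la+L$, and it is positive on the part of the axis between these lines. By Lemma \ref{lm:nodal}, $w_\la\ge0$ between them. Since $u$ is not symmetric about $\{x=\la\}$, Lemma \ref{lm:contact} gives $u_x>0$ on $\ovr\Om\cap\{x=\la\}$. So (iii) holds.

In this case $K\ge0$ on $[0,L]$ and $K(0)=K(L)=0$. Thus $K'(0)\ge0\ge K'(L)$, and \eqref{force} gives $m(0)\le m_0\le m(L)$. By Theorem \ref{th:cauchy}, either equality would imply that $u$ is the strip. Hence
\begin{equation}\label{minmax}
m(0)<m_0<m(L).
\end{equation}
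Finally, by Theorem \ref{th:cauchy} again, two solutions of type (iii) with the same value $m(0)$ coincide.
\end{proof}

\section{Existence of the periodic family}\label{sec:existence}

In this section $f$ is smooth, and we extend it smoothly to $\RR$. All solutions are then smooth up to the boundary \cite{KN}. The linearization of \eqref{pb} is the Robin problem
\begin{equation}\label{linear}
\mathcal Lv=\De v+f'(u)\,v=0\ \mbox{ in }\Om,\qquad\mathcal Bv=v_\nu-a\,v=0\ \mbox{ on }\pa\Om,
\end{equation}
where $a=-u_{\nu\nu}/c$. It is solved by $u_x$, $u_y$ and $xu_y-yu_x$. If $v$ and $w$ are two of its solutions, the field $v\na w-w\na v$ is divergence free and tangent to $\pa\Om$.

We first prove a compactness result. The use of the direction of $\na u$ together with a logarithmic cut-off function goes back to \cite{BCN2,FV}.

\begin{lm}\label{lm:compact}
Let $\mu_1>0$ and $0<\al<1$. For the bands with $\min m\ge\mu_1$, the function $\fhi$ is bounded away from zero, and $\fhi$ and $u$ are bounded in $C^{2,\al}$, uniformly.
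\end{lm}

\begin{proof}
Here the constants may depend on $\mu_1$ and $\al$. Lemmas \ref{lm:bounds} and \ref{lm:height} give $d\le\fhi\le6R$, with $d=\mu_1/C$. In $\ovr\Om\cap\{y>0\}$ we write $\na u=|\na u|(\sin\te,-\cos\te)$, with $|\te|<\pi/2$. Since $|\na u|^2\na\te=u_x\na u_y-u_y\na u_x$, we have
\begin{equation}\label{angle}
\mathrm{div}(|\na u|^2\na\te)=0,\qquad\te_\nu=0\ \mbox{ on }\pa\Om .
\end{equation}
Testing with $\te\eta^2$ gives $\int|\na u|^2|\na\te|^2\eta^2\le C\int|\na\eta|^2$ for every $\eta$ with compact support in $\{y>0\}$. In a frame adapted to $\na u$, one sees that $|D^2u|^2\le C\{|\na u|^2|\na\te|^2+(\De u)^2\}$. With a logarithmic cut-off function we obtain
\begin{equation}\label{small}
\int_{\Om\cap B_r(p)}|D^2u|^2\le\frac C{\log(d/4r)}+Cr^2\qquad\mbox{if }p\in\{y\ge d/2\},\quad r<d/4 .
\end{equation}

By periodicity, $|D^2u|$ attains its maximum $M$ at a point $p$, which we may take in $\{y\ge0\}$. Suppose that $M$ is large. Interior estimates give $\dist(p,\pa\Om)\le C/M$, so that $p\in\{y\ge d/2\}$. The rescaled function $\tilde u=Mu(p+\cdot/M)$ satisfies $|D^2\tilde u|\le1=|D^2\tilde u(0)|$, and the boundary of its domain has curvature at most $1/c$.

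Fix a point of that boundary, and rotate so that the exterior normal points upwards. The boundary arc through the point is a graph of small slope over an interval of fixed length. Below the arc we have $\tilde u_y\le-c/2$ down to a fixed depth, by the bound on $D^2\tilde u$. In particular, this region lies in the domain. Its height function $Y$ is bounded in $C^2$ and solves \eqref{hodograph}, with a rescaled right-hand side. Differentiating in $x$, we see that $Y_x$ solves a uniformly elliptic conormal problem with Lipschitz coefficients. Schauder's estimates \cite{GT} and the equation then bound $Y$, and hence $\tilde u$, in $C^{2,\al}$ in a smaller region of fixed size.

These estimates and the interior ones show that $|D^2\tilde u|\ge1/2$ on a subset of $B_1$ whose area is bounded from below. Since the integral in \eqref{small} is invariant under the rescaling, taking $r=1/M$ there gives $M\le C$.

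Consequently $u$ itself is bounded in $C^{2,\al}$ in boundary regions of fixed size, where \eqref{angle} is uniformly elliptic. By Harnack's inequality for the Neumann problem, the positive functions $\pi/2\pm\te$ change at most by a bounded factor along any arc of unit length of the graph of $\fhi$. On that graph $\fhi'=\tan\te$. An arc on which $|\te|\ge\pi/3$ has length less than $7R$, because $0<\fhi\le6R$. It follows that $\pi/2-|\te|\ge1/C$ on the whole graph. So $\fhi'$ is bounded, and the lemma follows.
\end{proof}

For a solution of type (iii), we consider the cell
$$
Q=\{0\le x\le L,\ 0\le y\le\fhi(x)\},
$$
and we call \emph{bottom} and \emph{top} its sides on $\{y=0\}$ and on $\pa\Om$. By Hopf's lemma, applied to $u_x$ and $u_y$, we have
\begin{equation}\label{hopf}
u_{xx}(0,0)>0,\qquad u_{xx}(L,y)<0\ \mbox{ for }|y|<\fhi(L),\qquad u_{yy}(x,0)<0 .
\end{equation}
Let $\mathcal K$ be the space of the solutions of \eqref{linear} that are even in both variables and $2L$-periodic in $x$.

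\begin{lm}\label{lm:kernel}
If $k\in\mathcal K$ and $k\not\equiv0$, then $\int_0^{\fhi(L)}k(L,y)\,u_{xx}(L,y)\,dy\ne0$.
\end{lm}

\begin{proof}
We claim that every component $D$ of $\{k\ne0\}$ in $Q$ meets both the top and the bottom. If $D$ misses the top, set $h=u$, and note that $\mathcal Lu=f'(u)u-f(u)\le0$ by \eqref{hyp}. If $D$ misses the bottom, set $h=-u_y$. In both cases $h>0$ and $\mathcal Lh\le0$ in $D$, and $h$ satisfies the same boundary conditions as $k$ on $D\cap\pa Q$.

Let $k_\veps=(|k|-\veps)_+\chi_D$. We test the inequality for $h$ with $k_\veps^2/h$, and the equation for $k$ with $k_\veps$. This gives
$$
\int_Qh^2\Big|\na\frac{k_\veps}h\Big|^2\le\int_Q\big\{|\na k_\veps|^2-f'(u)k_\veps^2\big\}-\int_{\rm top}a\,k_\veps^2=O(\veps).
$$
Hence $k/h$ is a non-zero constant on $D$. Then $D$ is the whole connected set $Q\cap\{h>0\}$, and $k$ is a multiple of $h$ in $Q$. But $h$ violates the condition for $k$ on the remaining side: $\mathcal Bu=-c$ on the top, and $u_{yy}\ne0$ on the bottom. The claim follows.

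Suppose now that $k$ has opposite signs at two points of the side $\{x=L\}$. By the claim, the lower point can be joined to the top, and the upper point to the bottom, by paths in $Q$ on which $k$ does not vanish. These paths must cross, which is impossible. So $k$ does not change sign on that side. It does not vanish identically there, because $k_x(L,y)=0$ and the Cauchy problem has a unique solution. We conclude by \eqref{hopf}.
\end{proof}

\begin{lm}\label{lm:open}
The set $I$ of the values $u(0,0)$ taken by the solutions of type {\rm(iii)} is open and non-empty.
\end{lm}

\begin{proof}
We describe a pair $(\Om,u)$ by a triple $(L,\phi,\hat u)$, through
$$
\fhi(L\xi)=\phi(\xi),\qquad u(L\xi,\phi(\xi)s)=\hat u(\xi,s),\qquad\xi\in\RR,\ |s|\le1 .
$$
Here $\phi>0$ and $\hat u$ are of class $C^{2,\al}$, even in each variable and $2$-periodic in $\xi$, and $\hat u=0$ for $|s|=1$. Let $\Phi(L,\phi,\hat u)$ be the pair formed by $\De u+f(u)$ and by the trace of $(c^2-|\na u|^2)/2c$ on $\pa\Om$, written in the variables $(\xi,s)$. It is a smooth map into the space of pairs in $C^\al\times C^{1,\al}$ with the same symmetries.

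At a band, the differential of $\Phi$ in the direction $(\dot L,\dot\phi,\dot{\hat u})$ is
$$
(\mathcal Lv,\mathcal Bv),\qquad v=\dot{\hat u}-s\,\dot\phi\,u_y-\dot L\,\xi\,u_x .
$$
Since $u_y\ne0$ on $\pa\Om$, the map $(\dot\phi,\dot{\hat u})\mapsto v$, with $\dot L=0$, is an isomorphism onto the even, $2L$-periodic functions in $C^{2,\al}(\ovr\Om)$. Therefore the partial differential $D_{(\phi,\hat u)}\Phi$ is a Fredholm operator of index zero. Its range consists of the pairs $(g,\gamma)$ such that $\int_Qkg=\int_{\rm top}k\gamma$ for all $k\in\mathcal K$.

Consider a solution of type (iii). The derivative $\pa_L\Phi$ corresponds to a multiple of $v=xu_x$, and Green's formula gives
$$
\int_Qk\,\mathcal Lv-\int_{\rm top}k\,\mathcal Bv=L\int_0^{\fhi(L)}k(L,y)\,u_{xx}(L,y)\,dy,\qquad k\in\mathcal K .
$$
By Lemma \ref{lm:kernel}, no $k\not\equiv0$ annihilates the range of $D\Phi$. So $D\Phi$ is onto and has index one, and the nearby zeros of $\Phi$ form a smooth curve.

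These zeros are positive solutions of \eqref{pb}, and hence bands. By \eqref{hopf} and $C^2$-closeness, they satisfy $m'>0$ on $(0,L)$. So they are of type (iii), with half-period $L$. By Theorem \ref{th:rigidity}, the continuous function $u(0,0)$ is injective along the curve. Hence $I$ is open.

It remains to find one solution of type (iii). The strip is a zero of $\Phi$ for every $L$. Let $\sigma_1<\sigma_2<\dots$ be the eigenvalues of $-\pa_y^2-f'(U)$ on $(-b_0,b_0)$, with the boundary condition $\mathcal Bv=0$, and let $\psi_1$ be the first eigenfunction. The function $U'$ is an eigenfunction with eigenvalue $0$ and has exactly one zero. So $\sigma_1<0=\sigma_2$, and the even eigenfunctions other than $\psi_1$ have positive eigenvalues.

For $L=\pi/\sqrt{-\sigma_1}$, the kernel of $D_{(\phi,\hat u)}\Phi$ at the strip is therefore spanned by $v=\psi_1(y)\cos\pi\xi$. Since $\mathcal L=L^{-2}\pa_\xi^2+\pa_y^2+f'(U)$, the derivative of $(\mathcal Lv,\mathcal Bv)$ with respect to $L$ is a non-zero multiple of $(v,0)$, which is not in the range. The theorem of Crandall and Rabinowitz \cite{CR} gives positive periodic solutions different from the strip. By Theorem \ref{th:rigidity}, they are of type (iii), up to a translation.
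\end{proof}

\begin{proof}[Proof of Theorem \ref{th:existence}]
Let $\mu_j\in I$ tend to $\mu\in(0,m_0]$. By Lemma \ref{lm:compact}, a subsequence of $u_{\mu_j}$ converges locally in $C^2$ to a non-negative solution in a domain $\{|y|<\fhi(x)\}$. The limit is positive by the strong maximum principle, and it satisfies $\min m=m(0)=\mu$. By Theorem \ref{th:rigidity}, it is the strip if $\mu=m_0$, and it is the unique solution of type (iii) with $u(0,0)=\mu$ otherwise. Thus $I$ is closed in $(0,m_0)$, and Lemma \ref{lm:open} gives $I=(0,m_0)$. The same argument proves the continuity in $\mu$ and the convergence to the strip.

We now let $\mu\to0$. We write $u$ for $u_\mu(x+L_\mu,y)$ and $L$ for $L_\mu$, so that $m$ and $\fhi$ decrease on $[0,L]$.

\smallskip
\emph{The period is bounded.} By \eqref{minmax}, the Jordan curves $\Ga_\mu=\{(m(x),m'(x)):x\in\RR\}$ surround the point $(m_0,0)$. By Theorem \ref{th:cauchy} they are disjoint, and hence nested. So $\max m$ increases to a limit $M_0>m_0$ as $\mu$ decreases to $0$. Moreover, there is $\veps>0$ such that, for all small $\mu$, we have $|m'|\ge\veps$ wherever $|m-m_0|\le\veps$. The part of $[0,L]$ where this happens has length at most $2$. On each of the two remaining intervals, $F(m)-c^2/2$ has a constant sign and is bounded away from zero. Since $K$ and $\int_0^Lm'^2$ are bounded, \eqref{force} bounds their lengths.

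Along a subsequence, therefore, $L\to L_0$ and $u\to u_0$ locally uniformly. The convergence is in $C^2_{\rm loc}$ on $\{u_0>0\}$. We have $u_0(0,0)=M_0$ and $u_0(L_0,0)=0$. Also, $\fhi(L)=\min\fhi\to0$. Otherwise $u_0$ would solve the equation in a strip about the axis, against the strong maximum principle.

\smallskip
\emph{The limit is radial.} Let $\sigma=(xu_y-yu_x)/u_y$, which is smooth in $Q$ by \eqref{hopf}. The field $u_y^2\na\sigma$ is divergence free, is tangent to the top and vanishes on the bottom. Since $\sigma=0$ for $x=0$ and $\sigma=L$ for $x=L$, we have
$$
\int_Qu_y^2|\na\sigma|^2=L\int_0^{\fhi(L)}(u_y^2-y\,u_yu_{xx})(L,y)\,dy .
$$
We use $u_{xx}=-u_{yy}-f(u)$ and integrate by parts. The right-hand side becomes
$$
\frac L2\int_0^{\fhi(L)}\{u_y^2+c^2-2F(u)\}(L,y)\,dy,
$$
which is at most $C\fhi(L)$ and tends to zero.

By monotonicity, the set $G=\{u_0>0,\ |x|<L_0\}$ is star-shaped about the origin, and $G\cap\{y>0\}$ is connected. The strong maximum principle gives $\pa_yu_0<0$ on the latter. So the function $\sigma$ associated with $u_0$ is constant there, and it vanishes for $x=0$. Thus $u_0$ is radial in $G$. It coincides there with the solution $v(r)$ of $v''+v'/r+f(v)=0$, $v(0)=M_0$, $v'(0)=0$. Hence $G=B_X$, where $X\le L_0$ is the first zero of $v$.

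\smallskip
\emph{The discs are tangent and solve \eqref{pb}.} By monotonicity, the set $\{u\le\veps\}$ contributes at most $C\veps$ to $K(x)$ and to $\int_0^Lm'^2$. We can therefore pass to the limit in the integrated form of \eqref{force}, which holds for $u_0$ on $(0,L_0)$. On $(X,L_0)$ it would read $0=c^2/2$, so $X=L_0$. On $(0,X)$, the proof of Lemma \ref{lm:force} gives the same identity for $u_0$ with $|v'(X)|$ in place of $c$. Hence $|v'(X)|=c$.

The limit is determined by $M_0$, so it does not depend on the subsequence.
\end{proof}

\end{document}
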